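\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.2cm]{geometry}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{defin}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Cx}{\mathbb{C}}
\newcommand{\Hp}{\mathbb{H}}
\newcommand{\Mk}{\mathbb{M}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\ms}[1]{\mathsf{#1}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\begin{center}
{\LARGE\bf Failure of forward dispersion relations for stable particles\\[2mm] in a 1+1 dimensional Wightman theory}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
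\end{center}

\vspace{20pt}
\centerline{\bf Abstract}
\vspace{8pt}

Causality is commonly taken to imply that the forward elastic amplitude of two stable massive particles is holomorphic in the upper half of the $s$-plane. The known proofs restrict the masses. We show that the statement is false in general, even under the full set of Wightman axioms. Given any two masses, we construct a 1+1 dimensional Wightman theory with a mass gap and two stable particles of nearly these masses, whose exact transmission amplitude has no holomorphic continuation to the upper half-plane. The obstruction comes from a complex singularity of a two-loop graph. We compute this singularity explicitly and show that the graph also has it in three and four dimensions.

\tableofcontents

\section{Introduction}

A dispersion relation for the forward elastic scattering of two stable particles expresses three properties of the amplitude $T(s)$, where $s$ is the squared centre of mass energy:
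\begin{itemize}
\item[i)] $T$ is the boundary value of a function holomorphic just above the physical values of $s$;
\item[ii)] this function continues holomorphically to the whole upper half-plane;
\item[iii)] the continuation grows at most polynomially.
\end{itemize}
Property ii) is the one usually regarded as the expression of causality, and it underlies the sum rules and positivity bounds drawn from forward amplitudes. In 1+1 dimensions it is the postulate that, inside the physical strip of the rapidity plane, a transmission amplitude is singular only on the imaginary axis.

The derivation of ii) from local commutativity was begun in \cite{GGT}. It was made rigorous for pion--pion and pion--nucleon scattering in \cite{BMP,BOT,Symanzik}, and was based on the Wightman axioms in \cite{Hepp64}. These proofs require inequalities between the masses and the thresholds which are stronger than stability. Forty years later, Martin \cite{Martin} could report that the list of proven cases had not grown since 1958. For general masses, Bros, Epstein and Glaser established i) \cite{BEG64} and, at fixed negative momentum transfer, analyticity in the cut plane outside a bounded region \cite{BEG65}. Whether a quantum field theory can really have singularities in such a region was left undecided. Jost \cite{Jost} gave a vertex function with complex singularities which is compatible with locality and with the spectral conditions. It is, however, a single function and not a field theory, so that it leaves room for positivity and unitarity to restore analyticity.

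More is known in perturbation theory. The anomalous thresholds of triangle graphs with stable masses are real, and so are the Coleman--Thun poles of two-dimensional integrable models \cite{CT}. In two dimensions and for equal external masses $M$, property ii) holds for all graphs whose internal masses exceed $M/\sqrt2$ \cite{Mizera}. Bootstrap studies have been confined to this range \cite{HPTRV}, or treat the real singularities beyond it under further hypotheses \cite{Correia}. On the other hand, Eden, Landshoff, Polkinghorne and Taylor \cite{ELPT} discovered that a box with one diagonal, now called the acnode graph, can have complex singularities which invalidate the Mandelstam representation. We refer to \cite{HM} for an account of how little is known about the physical sheet once the direct and crossed cuts overlap.

Here we prove that ii) does not follow from the Wightman axioms. The counterexample is a weakly coupled massive sine-Gordon model with several components in 1+1 dimensions, and the statement concerns its exact Haag--Ruelle amplitude. The masses of the two particles may be taken arbitrarily close to any prescribed values.

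The proof transfers a singularity from the acnode graph to the exact amplitude. Such a transfer is not legitimate for an asymptotic series. For instance, $\int_0^\infty \ee^{-zx-\lambda x^2}\dd x$ is entire in $z$ for $\lambda>0$, although every term of its expansion in $\lambda$ has a pole. It is legitimate for a convergent series, by a lemma of Hartogs type. This is why we use trigonometric interactions, whose Euclidean perturbation series converge, as Fr\"ohlich and Seiler showed for one component \cite{FS}. Locality and the spectral condition then carry the convergence to the complex mass shell. The analogous transport of asymptotic series is due to \cite{EEF}. The remaining ingredient is an exact splitting of the forward acnode graph into an explicit singular term and a term holomorphic in the upper half-plane.

Section \ref{S:setup} recalls the scattering theory that we use, defines the model and states the results. Section \ref{S:proof} contains the proofs. Subsection \ref{S:graph} treats the Feynman integral, Subsections \ref{S:axioms} and \ref{S:particles} construct the theory and its particles, and Subsections \ref{S:local}--\ref{S:end} carry out the transfer. The Hartogs type lemma is proved in Appendix \ref{S:app}.

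\section{Preliminary notions and main results}\label{S:setup}

\subsection{The forward amplitude}

We write $\Hp$ for the upper half-plane, $k\cdot x=k^0x^0-k^1x^1$ for the Minkowski product and $V_+$ for the open forward cone. The Fourier transform of a translation invariant four-point function is defined by
\begin{equation}
\int \ee^{\ii\sum_l k_l\cdot x_l}F(x)\,\dd x=(2\pi)^2\delta\Big(\sum_l k_l\Big)\widehat F(k),\qquad k\in\Mk=\Big\{(k_1,\dots,k_4):\sum_l k_l=0\Big\}.
\end{equation}
A Euclidean momentum $p$ is identified with $k=(\ii p^0,-\vec p\,)$, so that $k^2=-p^2$.

Consider a Wightman theory \cite{SW} in 1+1 dimensions with a unique vacuum $\Omega$ and a mass gap. Let $\chi_1,\chi_2$ be hermitian scalar fields with $\langle\chi_j\rangle=\langle\chi_1\chi_2\rangle=0$. We say that $\chi_j$ \emph{creates a stable particle} of mass $\ms M_j$ if its K\"all\'en--Lehmann measure has an isolated atom, of weight $Z_j>0$, at $\ms M_j^2$. If both fields do, Haag--Ruelle theory \cite{Hepp65,Ruelle} provides in- and out-states containing the two particles with rapidities $\theta_1\ne\theta_2$. By Poincar\'e invariance there is a bounded function $\ms S$ such that, for $\theta_1>\theta_2$ and $\theta_1'>\theta_2'$,
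\begin{equation}
{}^{\rm out}\langle\theta_1',\theta_2'\,|\,\theta_1,\theta_2\rangle^{\rm in}=(4\pi)^2\delta(\theta_1-\theta_1')\delta(\theta_2-\theta_2')\,\ms S(\theta_1-\theta_2).
\end{equation}
The forward, or transmission, amplitude $T$ is defined by
\begin{equation}
\ms S(\theta)=1+\frac{\ii\,T(s)}{4\ms M_1\ms M_2\sinh\theta}\qquad\text{with}\qquad s=\ms M_1^2+\ms M_2^2+2\ms M_1\ms M_2\cosh\theta .
\end{equation}

We agree that $\chi_3=\chi_1$ and $\chi_4=\chi_2$, and likewise for masses and weights. Let $\tau$ be the truncated time-ordered function of $\chi_1,\dots,\chi_4$. In our model it is defined by ordinary step functions, thanks to Lemma \ref{L:sharp}. Set
\begin{equation}\label{amp}
\mc A(k)=-\ii\prod_{l=1}^4\frac{\ms M_l^2-k_l^2}{\sqrt{Z_l}}\;\widehat\tau(k).
\end{equation}
We shall use two classical theorems. The first is the LSZ formula for distinct velocities \cite{Hepp65}; see \cite{EEF} for its use with sharp time ordering in two dimensions.

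\begin{theorem}\label{T:LSZ}
Let $q,p\in V_+$ have masses $\ms M_1,\ms M_2$ and rapidities $\theta_1>\theta_2$. Near $(q,p,-q,-p)$, the distribution $\mc A$ can be restricted to the mass shell $\{k_l^2=\ms M_l^2\}$, and the restriction is $T\big((k_1+k_2)^2\big)$.
\end{theorem}

The second is Epstein's form of the edge-of-the-wedge theorem \cite{Epstein,Rudin}. The statement for four cones follows by iterating the one for two.

\begin{theorem}\label{T:EOW}
Let $\mc O\subset\R^n$ be open, $k_0\in\mc O$, and let $\mc C_1,\dots,\mc C_4$ be open convex cones. Let $\mc C'$ be an open convex cone whose closure, apart from the origin, lies in their convex hull. There is a complex ball $B$ centred at $k_0$, depending only on these data, with the following property. If a distribution on $\mc O$ is a boundary value from each of the tubes $\R^n+\ii\mc C_l$, then on $B\cap\R^n$ it is the boundary value of a function holomorphic in $B\cap(\R^n+\ii\mc C')$.
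\end{theorem}

\begin{defin}
A connected open set $\mc U\subset\Hp$ is \emph{attached} to a physical point $s_0$ if it contains an upper half-disc centred at $s_0$. The amplitude \emph{continues to} $\mc U$ if, near $s_0$, it is the distributional boundary value of a function holomorphic on $\mc U$.
\end{defin}

A dispersion relation implies that $T$ continues to $\Hp$, whatever its subtractions and whatever the position of its real poles and cuts.

\subsection{The model}

\subsubsection{The masses and the interaction}

Fix positive numbers $M_1,M_2,m,\mu$ such that
\begin{equation}\label{masses}
M_2<2m\qquad\text{and}\qquad \mu+v<M_1<\mu+2m,\qquad\text{where}\qquad v=\sqrt{4m^2-M_2^2}.
\end{equation}
The two upper bounds are stability conditions. For example, one may take $\mu=m$ and $M_1=M_2=M$ with $\frac{1+\sqrt7}{2}<\frac Mm<2$. We put
\begin{equation}\label{sstar}
y_*=\frac{1}{2v}\sqrt{\big(M_1^2-(\mu+v)^2\big)\big(M_1^2-(\mu-v)^2\big)}\,,\qquad s_*=M_1^2+M_2^2+2\ii M_2\,y_*\in\Hp .
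\end{equation}

The acnode graph has vertices $1,2,3,4$, four edges $12,23,34,14$ of mass $m$ and one edge $13$ of mass $\mu$. We add an edge $e_1$ of mass $M_1$ joining $1$ to $3$, and an edge $e_2$ of mass $M_2$ joining $2$ to $4$. To each of the seven edges $e$, of mass $m_e$, we attach an independent Gaussian field $\phi_e$ on $\R^2$ with covariance $C_e=(-\Delta+m_e^2)^{-1}$. We denote their joint law by $\mathbb P$, and write $\chi_j=\phi_{e_j}$ and $m_0=\min_e m_e$. For $0<\beta<1$ and $\varsigma=\pm1$, let
\begin{equation}\label{model}
V=\varsigma V_1+V_2+V_3+V_4,\qquad V_r=\prod_{e\ni r}\frac{:\!\sin\beta\phi_e\!:}{\beta},\qquad
\dd\mathbb P_\Lambda\propto\exp\Big(\lambda\int_\Lambda V\Big)\dd\mathbb P ,
\end{equation}
where $\Lambda$ is a disc centred at the origin. A subset of $(0,1)$ is called \emph{sparse} if it lies in a set of finite measure for $\dd\lambda/\lambda$. A sparse set has density zero at the origin.

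\begin{theorem}\label{T:main}
Assume \eqref{masses}.
\begin{itemize}
\item[a)] For each $\beta$, $\varsigma$ and all small enough real $\lambda$, the measures $\mathbb P_\Lambda$ converge as $\Lambda\uparrow\R^2$. The limit defines a Wightman theory with a unique vacuum and a mass gap of at least $m_0/2$. The field $\chi_j$ creates a stable particle whose mass $\ms M_j(\lambda)$ tends to $M_j$ as $\lambda\to0$.
\item[b)] Let $s_0>2(M_1^2+M_2^2)$, and let $\mc U$ be attached to $s_0$ and contain $s_*$; for instance $\mc U=\Hp$. For every $\beta$ outside a sparse set there is a sign $\varsigma$ such that, for all small $\lambda>0$ outside a sparse set, $T$ does not continue to $\mc U$.
\end{itemize}
\end{theorem}

\begin{cor}\label{C:far}
For any $M_1,M_2,\epsilon,R>0$ there is a Wightman theory with two stable particles, of masses within $\epsilon$ of $M_1$ and $M_2$, whose forward amplitude does not continue to $\{s\in\Hp:|s|>R\}$. Its mass gap is bounded below in terms of $M_1$ and $M_2$ alone.
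\end{cor}

\begin{proof}
Fix $\mu$ with $\max(0,M_1-M_2)<\mu<M_1$ and let $m\downarrow M_2/2$. Then $v\to0$, so that \eqref{masses} eventually holds and $y_*\to\infty$. Apply Theorem \ref{T:main} with $s_0>R$.
\end{proof}

\subsubsection{The Feynman integral}

Here the dimension is $d\in\{2,3,4\}$. Let $I(k)$ be the Feynman integral of the acnode graph, with momentum $k_l$ attached to vertex $l$. At Euclidean momenta it is the Fourier transform of the product of the five covariances. Let $C_\mu$ and $D_u$ be the kernels of $(-\Delta+\mu^2)^{-1}$ and $(-\Delta+u)^{-2}$. Combining the two propagators at vertex $2$, and the two at vertex $4$, gives
\begin{equation}\label{I}
I(k)=\int_0^1\!\!\int_0^1\Pi\Big((k_1+\alpha k_2+\alpha'k_4)^2;\;m^2-\alpha(1-\alpha)k_2^2,\;m^2-\alpha'(1-\alpha')k_4^2\Big)\dd\alpha\,\dd\alpha',
\end{equation}
where $\Pi(-P^2;u,u')=\int\ee^{\ii Px}\,C_\mu D_uD_{u'}\,\dd^dx$. In Feynman parameters,
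\begin{equation}\label{Pi}
\Pi(z;u,u')=\int (L-\rho z)^{d-5}\,\dd\varpi(t),\qquad L=t_1u+t_2u'+t_3\mu^2,\qquad\rho=\Big(\sum_{i=1}^3t_i^{-1}\Big)^{-1},
\end{equation}
where $\dd\varpi=\Gamma(5-d)(4\pi)^{-d}\,t_1t_2\,(t_1t_2+t_2t_3+t_1t_3)^{-d/2}\dd t$ is a finite measure on the simplex $\sum t_i=1$. The Cauchy--Schwarz inequality gives
\begin{equation}\label{CS}
\rho\,\Theta\le L\qquad\text{with}\qquad\Theta=\big(\mu+\sqrt u+\sqrt{u'}\big)^2 .
\end{equation}
Hence $\Pi$ is jointly holomorphic near every point with $u,u'>0$ and $z\notin[\Theta,\infty)$.

Recall that $q^2\notin[0,\infty)$ when $\Im q\in V_+$. With $p_0=(M_2,\vec0\,)$, formula \eqref{I} therefore defines
\begin{equation}
J(\zeta,\omega)=I(q,p_0,-q,-p_0),\qquad \zeta=q^2,\qquad\omega=q^0,
\end{equation}
for $\Im q\in V_+$, and also for $q$ near $0$. The boundary value of $J$ at $\omega>0$ is the forward amplitude with Feynman's prescription, because the momentum in the first argument of $\Pi$ has positive energy whenever it reaches the threshold. On the mass shell, $s=M_1^2+M_2^2+2M_2\omega$, and $s_*$ corresponds to $\omega=\ii y_*$.

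\begin{theorem}\label{T:graph}
Assume \eqref{masses} and let $\omega_0>M_1$. For small $\epsilon>0$, $J$ continues holomorphically, with a bound polynomial in $1/\Im\omega$, to
\begin{equation}
\mc V=\big\{|\zeta-M_1^2|<\epsilon,\quad|\omega-\omega_0|<\epsilon,\quad\Im\omega>0,\quad\Im\zeta>-\epsilon\Im\omega\big\}.
\end{equation}
The on-shell amplitude $j(\omega)=J(M_1^2,\omega)$ continues within $\Hp$ to the ray $\{\ii y:y>y_*\}$ and is singular at $\ii y_*$. If $d=2$, then
\begin{equation}\label{pole}
j(\omega)-\frac{v+\varkappa}{4M_2^2v^2\,\varkappa\,\big(2v\varkappa+v^2+\mu^2-M_1^2\big)},\qquad\varkappa=\sqrt{\mu^2-\omega^2},\quad\Re\varkappa>0,
\end{equation}
is holomorphic on $\Hp$. In that case $j$ is meromorphic on $\Hp$ and has a simple pole at $\ii y_*$.
\end{theorem}

\section{Proof of the main results}\label{S:proof}

\subsection{The singularity of the Feynman integral}\label{S:graph}

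The idea is to let $\alpha$ and $\alpha'$ in \eqref{I} run over the whole real line. The extended integral is explicit, and the part that has been added has no complex singularity.

\begin{proof}[Proof of Theorem \ref{T:graph}]
Put $\alpha=\frac12+a$, $\alpha'=\frac12+b$, $c=a-b$ and $m_a=(v^2/4+a^2M_2^2)^{1/2}$. Then $J=J_{1/2}$, where
\begin{equation}
J_R(\zeta,\omega)=\int_{[-R,R]^2}\Pi\big(\zeta+2cM_2\omega+c^2M_2^2;\,m_a^2,m_b^2\big)\dd a\,\dd b .
\end{equation}
Now $\Theta=(\mu+m_a+m_b)^2\ge(\mu+|c|M_2)^2$. We set $X=\rho/(L-\rho c^2M_2^2)$ and $Y=2cM_2X$. By \eqref{CS},
\begin{equation}\label{XY}
0\le X\le\frac1{\Theta-c^2M_2^2}\le\frac1{\mu^2},\qquad|Y|\le\frac1\mu .
\end{equation}
In terms of the positive measure $\dd\nu=(L-\rho c^2M_2^2)^{d-5}\dd\varpi\,\dd a\,\dd b$, one has
\begin{equation}\label{JR}
J_R(\zeta,\omega)=\int_{|a|,|b|\le R}(1-X\zeta-Y\omega)^{d-5}\dd\nu .
\end{equation}

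\smallskip\noindent\emph{The limit $R\to\infty$.} For $(\zeta,\omega)$ near $(0,0)$, the position space formula for $\Pi$ gives
\begin{equation}
J_R=\int\ee^{-\omega x^0}\cos\big(x^1\sqrt{\omega^2-\zeta}\big)\,C_\mu(x)\,\psi_R(x)^2\,\dd^dx,\qquad\psi_R(x)=\int_{-R}^R\ee^{aM_2x^0}D_{m_a^2}(x)\,\dd a .
\end{equation}
Insert $D_u(x)=\int_0^\infty t\,(4\pi t)^{-d/2}\ee^{-tu-|x|^2/4t}\dd t$. The Gaussian integral over $a\in\R$ cancels the dependence on $x^0$, and shows that $\psi_R$ increases to $G_{v/2}(\vec x)/(2M_2)$. Here $G_\kappa$ is the kernel of $(-\Delta+\kappa^2)^{-1}$ on $\R^{d-1}$. The function $|x|\ee^{\eta|x|}C_\mu(x)G_{v/2}(\vec x)^2$ is integrable for small $\eta>0$. By dominated convergence and an integration over $x^0$, the difference $J_R-J_R(0,0)$ thus converges, uniformly near $(0,0)$, to
\begin{equation}\label{Js}
J_{\rm s}(\zeta,\omega)=\frac1{4M_2^2}\int_{\R^{d-1}}G_{v/2}(\vec x)^2\Big\{\cos\big(x^1\sqrt{\omega^2-\zeta}\big)\,G_\varkappa(\vec x)-G_\mu(\vec x)\Big\}\dd\vec x .
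\end{equation}
In particular $\partial_\zeta J_R(0,0)$ and $\partial_\omega^2J_R(0,0)$ stay bounded. By \eqref{JR}, this means that $\int(X+Y^2)\dd\nu<\infty$. Since $Y$ is odd under $(a,b)\mapsto(-a,-b)$, we obtain, near $(0,0)$,
\begin{equation}\label{split}
J=J(0,0)+J_{\rm s}-Q,\qquad Q=\int_{\max(|a|,|b|)\ge1/2}\Big\{(1-X\zeta-Y\omega)^{d-5}-1-(5-d)Y\omega\Big\}\dd\nu .
\end{equation}

Wherever $1-X\zeta-Y\omega$ stays away from zero, the integrand of $Q$ is $O(X+Y^2)$ and $Q$ is holomorphic. This is the case for $\Im q\in V_+$, by compactness of the range \eqref{XY}. Indeed, a zero with $X>0$ would make the square of $q+(Y/2X,\vec0\,)$ positive, and a zero with $X=0$ would make $\omega$ real. The integral \eqref{Js} is holomorphic where $\omega\in\Hp$ and
\begin{equation}\label{conv}
\big|\Im\sqrt{\omega^2-\zeta}\,\big|<v+\Re\varkappa .
\end{equation}
This holds for $\Im q\in V_+$, since the left side is then at most $|\Im\vec q\,|<\Im\omega\le\Re\varkappa$. So \eqref{split} is valid for $\Im q\in V_+$. Condition \eqref{conv} also holds on $\mc V$ for small $\epsilon$, and $J_{\rm s}$ is bounded there.

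\smallskip\noindent\emph{The remainder.} Let $\max(|a|,|b|)\ge\frac12$. Then one of $m_a,m_b$ is at least $m$, and $|m_a-m_b|\le|c|M_2$. Therefore $\sqrt\Theta+|c|M_2\ge\mu+2m>M_1$. Since also $\sqrt\Theta>|c|M_2$, we get, for $c\le0$,
\begin{equation}
M_1^2+2cM_2\omega_0+c^2M_2^2\le(M_1-|c|M_2)^2<\Theta .
\end{equation}
Thus the ratio $r=(M_1^2+2cM_2\omega_0)/(\Theta-c^2M_2^2)$ is less than $1$ for $c\le0$. The set of $(a,b)$ with $c\le1$ and $r\ge\frac12$ is compact. In view of \eqref{XY}, there are $\epsilon_1,\epsilon_2>0$ such that, on the domain of integration of $Q$,
\begin{equation}
1-XM_1^2-Y\omega_0\ge\epsilon_2\qquad\text{whenever}\qquad c\le\epsilon_1 .
\end{equation}
For such $c$, the quantity $1-X\zeta-Y\omega$ stays away from zero on $\mc V$ if $\epsilon$ is small. As $Y$ is real, it also does so for $\zeta=M_1^2$, locally uniformly in $\omega\in\Hp$. For $c\ge\epsilon_1$ it equals $1-Yw$ with $w=\omega+\zeta/(2cM_2)$, and $|1-Yw|\ge\Im w/|w|$. If $\epsilon\le\epsilon_1M_2$, then $\Im w\ge\frac12\Im\omega$ both on $\mc V$ and for $\zeta=M_1^2$. It follows that \eqref{split} continues $J$ to $\mc V$ with the stated bound, and that $Q(M_1^2,\cdot)$ is holomorphic on all of $\Hp$.

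\smallskip\noindent\emph{The singular term.} For $d=2$ one has $G_\kappa(x)=\ee^{-\kappa|x|}/2\kappa$, and $J_{\rm s}(M_1^2,\omega)$ is the fraction in \eqref{pole} up to a constant. Its denominator vanishes at $\varkappa=(M_1^2-v^2-\mu^2)/2v$. This value exceeds $\mu$ because $M_1>\mu+v$, and it is taken at $\omega=\ii y_*$.

For general $d$, let $\varkappa_1=\sqrt{M_1^2-\omega^2}$. On the mass shell, \eqref{conv} reads $\Re\Xi>0$, where
\begin{equation}
\Xi=v+\varkappa-\varkappa_1=v-\frac{M_1^2-\mu^2}{\varkappa+\varkappa_1}.
\end{equation}
This holds just above $[\omega_0,\infty)$ and for all large $\omega\in\Hp$. It also holds for $\omega=\ii y$ with $y>y_*$, since $\partial_y\Xi>0$ and $\Xi$ vanishes at $y_*$. On this ray the angular integration in \eqref{Js} produces a product of Bessel functions. By their asymptotic expansions, which may be differentiated, the $y$-dependent part of the radial integrand behaves like a positive multiple of $|\vec x|^{2-d}\ee^{-\Xi|\vec x|}$ at infinity. Hence $\partial_y^2J_{\rm s}(M_1^2,\ii y)$ diverges like $\Xi^{d-5}$ as $y\downarrow y_*$.
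\end{proof}

From now on $d=2$.

\subsection{The Wightman axioms}\label{S:axioms}

Expanding the sines gives $V=\sum_{\ms q}a_{\ms q}:\!\ee^{\ii\beta\ms q\cdot\phi}\!:$, a finite sum over vectors $\ms q=(\ms q_e)$ with entries $0,\pm1$, at most four of which are non-zero. The model is therefore a gas of particles with charges $\ms q$. We decompose $C_e=\int_0^\infty\dot C_{e,t}\,\dd t$ with $\dot C_{e,t}=D_{m_e^2+t}$, and regularise by stopping the integral at some $\bar t\ge1$. The next bound is that of Brydges and Kennedy \cite{BK}. We give the proof because we shall need it for complex kernels.

\begin{lemma}\label{L:tree}
Let $\dot C_{e,t}$, $0\le t\le\bar t$, be any bounded, even, continuous complex kernels, piecewise continuous in $t$, with positive definite real parts and $\dot C_{e,t}(0)=1/(4\pi(m_e^2+t))$. The Ursell functions $\ms u_N$ of the pair potential $U_{ij}=\beta^2\sum_e\ms q_{i,e}\ms q_{j,e}\int_0^{\bar t}\dot C_{e,t}(x_i-x_j)\dd t$ satisfy
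\begin{equation}\label{tree}
|\ms u_N|\le\sum_{\rm trees}\ \prod_{ij\in{\rm tree}}\ms w(x_i-x_j),\qquad\ms w(x)=\sum_e\int_0^{\bar t}\Big(1+\frac t{m_0^2}\Big)^{1/\pi}|\dot C_{e,t}(x)|\,\dd t ,
\end{equation}
where the sum runs over the trees on $\{1,\dots,N\}$.
\end{lemma}

\begin{proof}
Let $\dot U_{ij}(t)$ be the integrand of $U_{ij}$. For a set $P$ of particles, let $\dot U_P$ be the sum of $\dot U_{ij}$ over the pairs in $P$, and let $\ms u_P(t)$ be the Ursell function of the potential $\int_t^{\bar t}\dot U_{ij}$. It equals $1$ if $|P|=1$. For $|P|\ge2$, one has $\ms u_P(\bar t)=0$ and
\begin{equation}\label{flow}
-\partial_t\ms u_P=-\dot U_P\,\ms u_P-\frac12\sum_{P=P'\sqcup P''}\ \sum_{i\in P',\,j\in P''}\dot U_{ij}\,\ms u_{P'}\ms u_{P''} .
\end{equation}
Positive definiteness gives $-\Re\dot U_P\le\frac12|P|\gamma\le(|P|-1)\gamma$, with $\gamma(t)=1/(\pi(m_0^2+t))$. Consider the sum over trees built on the bond $\sum_e\int_t^{\bar t}|\dot C_{e,t'}|\exp\big(\int_t^{t'}\gamma\big)\dd t'$. It solves \eqref{flow} with $-\dot U_P$ replaced by $(|P|-1)\gamma$ and $-\dot U_{ij}$ by $\sum_e|\dot C_{e,t}(x_i-x_j)|$. By Duhamel's formula and induction on $|P|$, it dominates $|\ms u_P(t)|$. Now take $t=0$.
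\end{proof}

\begin{prop}\label{P:axioms}
For small real $\lambda$, the measures $\mathbb P_\Lambda$ converge and define a Wightman theory with a unique vacuum and a mass gap of at least $m_0/2$. For real $f=(f_e)$, the limit satisfies
\begin{equation}\label{gauss}
\big\langle\ee^{\phi(f)}\big\rangle\le\ee^{(f,Cf)} .
\end{equation}
The Fourier transform of the Euclidean cumulant of $\chi_1,\dots,\chi_4$ is $\prod_l(M_l^2-k_l^2)^{-1}\mc K_\lambda(k)$, where $\mc K$ is jointly holomorphic in $\lambda$ near $0$ and in $k$ in a complex ball around $0$. The ball does not depend on $\beta$.
\end{prop}

\begin{proof}
For $\dot C_{e,t}=D_{m_e^2+t}$ one has $\int\dot C_{e,t}(x)\ee^{m_0|x|/2}\dd x=O((1+t)^{-2})$. So $\ms w(x)\ee^{m_0|x|/2}$ is integrable, even for $\bar t=\infty$. A Gaussian shift and the Mayer expansion give
\begin{equation}\label{mayer}
\log\big\langle\ee^{\phi(f)}\big\rangle_\Lambda=\frac12(f,Cf)+\sum_{N\ge1}\frac{\lambda^N}{N!}\sum_{\ms q_1,\dots,\ms q_N}\prod_ia_{\ms q_i}\int_{\Lambda^N}\ms u_N\,\big(\ee^{\ii\Phi}-1\big)\dd x,\qquad\Phi=\beta\sum_i\ms q_i\cdot(Cf)(x_i).
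\end{equation}
There are $N^{N-2}$ trees. By \eqref{tree}, the series converges for small complex $\lambda$, uniformly in $\bar t$ and $\Lambda$. At fixed $\Lambda$, the series for the logarithm of the partition function converges uniformly in $\bar t$ as well. Since $\beta^2|\ms q|^2<4\pi$, the regularised $\int_\Lambda V$ converges in $L^2(\mathbb P)$ as $\bar t\to\infty$, and the bounds at $2\lambda$ and $2f$ give uniform integrability. Hence \eqref{mayer} holds without regularisation, and it has a Euclidean invariant limit as $\Lambda\uparrow\R^2$. The limit is reflection positive because each $\mathbb P_\Lambda$ is.

Changing the signs of the fields along a cycle of the seven-edge graph leaves $V$ invariant. This gives $\langle\phi_e\rangle=\langle\chi_1\chi_2\rangle=0$. We may therefore replace $\ee^{\ii\Phi}-1$ by $\ee^{\ii\Phi}-1-\ii\Phi$, whose modulus is at most $2N\sum_i|Cf(x_i)|^2$. The series in \eqref{mayer} is then $O(|\lambda|\,\|Cf\|_2^2)$, and $\|Cf\|_2^2\le m_0^{-2}(f,Cf)$. This proves \eqref{gauss}.

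Apart from the free covariance, the cumulant of $\phi_{f_1},\dots,\phi_{f_n}$, for edges $f_1,\dots,f_n$, is obtained by applying $C_{f_1}\otimes\dots\otimes C_{f_n}$ to the measure
\begin{equation}\label{K}
\sum_{N\ge1}\frac{\lambda^N}{N!}\sum_{\ms q_1,\dots,\ms q_N}\prod_ia_{\ms q_i}\int\ms u_N\prod_{l=1}^n\Big(\ii\beta\sum_i\ms q_{i,f_l}\,\delta(y_l-x_i)\Big)\dd x .
\end{equation}
By \eqref{tree}, all cumulants decay exponentially at rate $m_0/2$, and the claim about $\mc K$ follows. Finally, a Euclidean invariant, reflection positive measure which obeys \eqref{gauss} and clusters at rate $m_0/2$ defines a Wightman theory with a unique vacuum and a gap of at least $m_0/2$. This is the Osterwalder--Schrader theorem \cite{OS}, \cite[Chapters 6 and 19]{GJ}.
\end{proof}

\subsection{One-particle states}\label{S:particles}

We next show that the self-energy of $\chi_j$ decays faster than its free propagator. To do so we deform the covariances analytically and apply the maximum principle, an idea due to Spencer \cite{Spencer}.

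\begin{prop}\label{P:particles}
There is $\delta>0$, depending only on the masses, such that for small real $\lambda$ the K\"all\'en--Lehmann measure of $\chi_j$ on $|\zeta-M_j^2|<\delta$ is a single atom. Its position $\ms M_j(\lambda)^2$ and its weight $Z_j(\lambda)$ are holomorphic near $\lambda=0$, with $\ms M_j(0)=M_j$ and $Z_j(0)=1$.
\end{prop}

\begin{proof}
Let $\kappa_1=\min(M_1+m_0,2m+\mu)$ and $\kappa_2=\min(M_2+m_0,2m)$. By \eqref{masses} we can fix $\sigma<1$ with $\sigma\kappa_j>M_j$. Let $K=\sum\lambda^NK_N$ be the measure \eqref{K} with two $\chi_j$ legs, viewed as a measure in $y_2-y_1$, and let
\begin{equation}
\Sigma=K*(\delta_0+C_{e_j}*K)^{-1}=\sum_{N\ge1}\lambda^N\Sigma_N .
\end{equation}
We first keep $\bar t$ finite. The covariances are then bounded, so $K_N$ is an absolutely convergent sum of connected Feynman graphs with $N$ vertices. A vertex of type $r$ carries an odd number of $e$-half-lines for each $e\ni r$, external legs included, and no others. The measure $\Sigma_N$ is the sum of those graphs in which no single $\chi_j$-line separates the two legs.

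\smallskip\noindent\emph{Cuts.} In a graph of $\Sigma_N$, take a set of vertices which contains the first leg and not the second. We claim that the lines leaving it have total mass at least $\kappa_j$. Let $S\subset\{1,2,3,4\}$ consist of the types that occur in the set an odd number of times. For $e\ne e_j$, the number of outgoing $e$-lines is odd exactly when $S$ separates the ends of $e$. For $e=e_j$ the rule is reversed, because of the leg. If $S$ does not separate the ends of $e_j$, there is thus an outgoing $\chi_j$-line. It is not the only outgoing line, so the mass is at least $M_j+m_0$. Otherwise the outgoing lines include a cut of the acnode graph between the ends of $e_j$. Such a cut has mass at least $2m+\mu$ for $j=1$ and at least $2m$ for $j=2$.

\smallskip\noindent\emph{Deformation.} Take $0\le\eta\in C_c^\infty(-1,1)$ whose integer translates sum to $1$. For $\ell\ge1$, put $\eta_n(x)=\eta(|x|-\ell-n)$ if $n\ge1$, and $\eta_0=1-\sum_{n\ge1}\eta_n$. Replace each regularised covariance by
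\begin{equation}
C_e^z(x)=C_e(x)\sum_{n\ge0}\eta_n(x)\,\ee^{znm_e},\qquad\Re z\le\sigma .
\end{equation}
The difference $C_e^z-C_e$ is supported in $|x|\ge\ell$. Its derivatives of order at most four are $O(\ee^{-m_e|x|+\sigma m_e(|x|-\ell)})$, uniformly in $z$, $\ell$ and $\bar t$. We fix $\ell$ so large that its Fourier transform is bounded by $(p^2+m_e^2+1)^{-2}$. Adding this difference to $\dot C_{e,t}$ for $0\le t\le1$ preserves the hypotheses of Lemma \ref{L:tree}. Hence $K_N^z$, and so $\Sigma_N^z$, is holomorphic in $z$ and has total variation at most $c_1^N$, with $c_1$ independent of $z$ and $\bar t$.

For $\Re z\le0$ one has $|C_e^z(x)|\le C_e(x)\exp\big(\Re z\;m_e(|x|-\ell-1)_+\big)$. Consider a graph of $\Sigma_N$ whose legs are at distance at least $R$, and project it on the line joining them. The points between the legs that are farther than $\ell+1$ from all projected vertices have measure at least $R_N=R-2N(\ell+1)$. Each of them defines a cut as above. Integrating over these points gives
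\begin{equation}
\sum_{\rm lines}m_e\,\big(\text{length}-\ell-1\big)_+\ge\kappa_jR_N .
\end{equation}
Let $|g|\le1$ be supported in $|x|\ge R$. It follows that $\ee^{-z\kappa_jR_N}\Sigma_N^z(g)$ is bounded on $\Re z\le0$, and so on $\Re z\le\sigma$. By the Phragm\'en--Lindel\"of principle it is bounded by its supremum on $\Re z=\sigma$. At $z=0$ this yields
\begin{equation}
|\Sigma_N(g)|\le\big(c_1\ee^{2\sigma\kappa_j(\ell+1)}\big)^N\ee^{-\sigma\kappa_jR}.
\end{equation}
The bound is uniform in $\bar t$ and therefore holds for $\bar t=\infty$.

\smallskip\noindent\emph{The pole.} For small $\lambda$, the Fourier transform $\widehat\Sigma$ is now a holomorphic function of $\lambda$ and of $\zeta=-p^2$ in the region $|\Re\sqrt\zeta|<\sigma\kappa_j$, and it is $O(\lambda)$ on compact subsets. The Stieltjes transform of the K\"all\'en--Lehmann measure is $(M_j^2-\zeta-\widehat\Sigma)^{-1}$. By Rouch\'e's theorem it has exactly one pole in a fixed disc around $M_j^2$, and the pole is simple. The implicit function theorem gives the holomorphic dependence on $\lambda$.
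\end{proof}

This completes the proof of part a) of Theorem \ref{T:main}.

\subsection{Local analyticity}\label{S:local}

We now connect the Euclidean region to the physical amplitude through a complex domain that does not depend on $\beta$, $\varsigma$ or $\lambda$. The argument is a local form of that of \cite{BEG64}. For a permutation $\pi$ of $\{1,2,3,4\}$, let $W_\pi$ be the truncated Wightman function of $\chi_{\pi(1)}(x_{\pi(1)}),\dots,\chi_{\pi(4)}(x_{\pi(4)})$, in this order. For $n=1,2,3$, write
\begin{equation}
t_n=x^0_{\pi(n)}-x^0_{\pi(n+1)},\qquad P_n=\{\pi(1),\dots,\pi(n)\}.
\end{equation}

\begin{lemma}\label{L:sharp}
After smearing in space only, $W_\pi$ is bounded and continuous on $\{\Im t_n\le0\}$ and holomorphic in the interior. It decays exponentially in $\sum_n|\Im t_n|$.
\end{lemma}

\begin{proof}
Let $h$ be real with $\|h\|_2=1$. By \eqref{gauss}, the Euclidean field $\chi_j(t,h)$ at sharp time $t$ exists in every $L^p$, and
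\begin{equation}
\Big\langle\exp\int g(t)\chi_j(t,h)\dd t\Big\rangle\le\ee^{(g,Ag)},\qquad A=(-\partial_t^2+m_0^2)^{-1}.
\end{equation}
Take $g$ to be $m_0/2$ times a white noise on $[0,t']$ and average over it, using finite-dimensional approximations and Fatou's lemma. The compression $A'$ of $A$ to $[0,t']$ has norm at most $m_0^{-2}$ and trace $t'/2m_0$. So
\begin{equation}
\Big\langle\exp\frac{m_0^2}8\int_0^{t'}\chi_j(t,h)^2\dd t\Big\rangle\le\det\Big(1-\frac{m_0^2}2A'\Big)^{-1/2}\le\ee^{m_0t'/4}.
\end{equation}
Let $H$ be the Hamiltonian, $\chi_j(h)$ the time-zero field and $U=\min\big(m_0^2\chi_j(h)^2/8,\,n\big)$. If $\psi$ is the vector defined by a bounded positive-time functional $F$, the Feynman--Kac formula gives $(\psi,\ee^{-t'(H-U)}\psi)\le\|F\|_\infty^2\,\ee^{m_0t'/4}$ for all $t'$. Such vectors are dense, so $U\le H+m_0/4$ by the spectral theorem. Letting $n\to\infty$ shows that $\chi_j(h)(H+1)^{-1/2}$ is bounded.

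Since the measure $K$ of Subsection \ref{S:particles} is finite, the K\"all\'en--Lehmann measure has total mass $1$. Thus $\|H^{1/2}\chi_j(h)\Omega\|^2=\frac12$. It follows that $\chi_i(h')\ee^{-\ii tH}\chi_j(h)\Omega$ is continuous on $\Im t\le0$, holomorphic inside, and of norm $O(\ee^{-m_0|\Im t|/2})$. Up to two products of two-point functions, which have the stated properties, $W_\pi$ is the matrix element of $\ee^{-\ii t_2H}(1-|\Omega\rangle\langle\Omega|)$ between two such vectors.
\end{proof}

We now fix the geometry. Write $s_0=M_1^2+M_2^2+2M_2\omega_0$, so that $\omega_0>M_1$, and put
\begin{equation}
q_0=\Big(\omega_0,\sqrt{\omega_0^2-M_1^2}\Big),\qquad p_0=(M_2,0),\qquad k_0=(q_0,p_0,-q_0,-p_0).
\end{equation}
The hypothesis on $s_0$ says that $(q_0-p_0)^2<0$. Let $\mc O\subset\Mk$ be a neighbourhood of $k_0$ on which
\begin{equation}\label{O}
|k_l^2-M_l^2|<\delta,\qquad k_1+k_2\in V_+,\qquad(k_1+k_3)^2<m_0^2/4,\qquad(k_1+k_4)^2<0 .
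\end{equation}
Consider the cones
\begin{equation}
\mc C_l=\{y\in\Mk:y_n\in-V_+\text{ for }n\ne l\}\quad(l=1,2),\qquad\mc C_l=\{y\in\Mk:y_n\in V_+\text{ for }n\ne l\}\quad(l=3,4).
\end{equation}
Their convex hull is $\mc C=\{y:y_1+y_2\in V_+\}$. Indeed, they lie in $\mc C$. Moreover, the vectors whose only non-zero entries are $y_n=-y_{n'}\in V_+$ lie in their closures for $(n,n')=(1,2),(2,1),(3,4),(4,3),(1,3)$, and every element of $\mc C$ is a sum of these.

Since $q_0$ and $p_0$ are linearly independent, the variables $\zeta_l=k_l^2$, $s=(k_1+k_2)^2$ and the rapidity $\vartheta$ of $k_1+k_2$ form a real-analytic chart $\xi$ near $k_0$. We write $\xi_0$ and $\vartheta_0$ for their values at $k_0$, and identify tangent vectors at $k_0$ in the two coordinate systems. Both $\partial_s$ and $y'=(\mathbf e,0,-\mathbf e,0)$, with $\mathbf e=(1,0)$, belong to $\mc C$. Choose open convex cones $\mc C''\Subset\mc C'\Subset\mc C$ containing them. Let $B$ be the ball of Theorem \ref{T:EOW}, and set
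\begin{equation}
\mc T=\Mk+\ii\mc C_1,\qquad\mc B=B\cap(\Mk+\ii\mc C'),\qquad\mc D=\mc T\cup\mc B .
\end{equation}
The convex sets $\mc T$ and $\mc B$ meet, because $y'\in\overline{\mc C_1}\cap\mc C'$. For small $r$, the wedge $\mc W=\{|\xi-\xi_0|<r,\ \Im\xi\in\mc C''\}$ lies in $\mc B$. Finally, let $D_0\subset\mc U$ be a small upper half-disc centred at $s_0$.

\begin{prop}\label{P:local}
For small real $\lambda$ there is a holomorphic function $\mc A_\lambda$ on $\mc D$ such that
\begin{equation}\label{germ}
\mc A_\lambda(k)=\prod_{l=1}^4\frac{\ms M_l(\lambda)^2-k_l^2}{\sqrt{Z_l(\lambda)}\,(M_l^2-k_l^2)}\;\mc K_\lambda(k)\qquad\text{for $k\in\mc T$ near $0$}.
\end{equation}
Near $s_0$, the amplitude $T$ is the boundary value of
\begin{equation}\label{tl}
T_\lambda(s)=\mc A_\lambda\big(\zeta_l=\ms M_l(\lambda)^2,\ s,\ \vartheta_0\big),\qquad s\in D_0 .
\end{equation}
\end{prop}

\begin{proof}
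Lemma \ref{L:sharp} allows us to multiply $W_\pi$ by step functions. We define
\begin{equation}
\tau=\sum_\pi W_\pi\prod_{n=1}^3\mathbf 1_{t_n>0},\qquad R_l=\sum_\pi W_\pi\prod_{n=1}^3\big(\mathbf 1_{t_n>0}-\mathbf 1_{l\notin P_n}\big),\qquad A_l=\sum_\pi W_\pi\prod_{n=1}^3\big(\mathbf 1_{t_n>0}-\mathbf 1_{l\in P_n}\big).
\end{equation}
The function $R_l$ vanishes unless $x_l$ is the latest point. In that case it is the nested commutator of $\chi_l(x_l)$ with the other three fields, taken in order of decreasing time. By locality, this commutator vanishes unless each point lies in the past cone of one of those before it. Hence $R_l$ is supported where $x_l-x_n\in\overline{V_+}$ for all $n$. Likewise, $A_l$ is supported where $x_n-x_l\in\overline{V_+}$. Thus $\widehat R_1,\widehat R_2,\widehat A_3,\widehat A_4$ are boundary values from the tubes over $\mc C_1,\dots,\mc C_4$.

We claim that all four agree with $\widehat\tau$ on $\mc O$ after multiplication by $\prod_l(\ms M_l^2-k_l^2)$. Expand the products. In each term of the difference with $\tau$, the step function of some $t_n$ is missing, for an $n$ with $P_n\ne\{1,2\}$. The remaining step functions are invariant under a common translation of the points in $P_n$. They therefore commute with multiplication by functions of the momentum $\sum_{l\in P_n}k_l$. On the support of $\widehat W_\pi$, this momentum lies in $V_+$ and has square at least $m_0^2/4$. If $|P_n|=2$, this is incompatible with \eqref{O}. If $|P_n|=1$ or $3$, the momentum is, up to sign, that of a single field $\chi_l$ standing next to the vacuum. By Proposition \ref{P:particles}, the factor $\ms M_l^2-k_l^2$ then annihilates the term on $\mc O$. The claim is proved.

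By Theorem \ref{T:EOW}, the distribution \eqref{amp} is a boundary value from $\mc B$. The resulting function agrees on $\mc T\cap\mc B$ with $-\ii\prod_lZ_l^{-1/2}(\ms M_l^2-k_l^2)\,\widehat R_1$, as both have the same boundary value. This defines $\mc A_\lambda$ on $\mc D$.

At a Euclidean point of $\mc T$, write $\sum_{l\in P_n}k_l^0=\ii\epsilon_n$. Then $\epsilon_n>0$ if $1\in P_n$, and $\epsilon_n<0$ otherwise. In $\widehat R_1$, the variable $t_n$ is integrated with weight $\ee^{-\epsilon_nt_n}$ from $0$ to $+\infty$ in the first case, and from $0$ to $-\infty$ in the second. By Lemma \ref{L:sharp}, both contours can be turned onto the negative imaginary axis. Summing over $\pi$, we find that $\widehat R_1$ is $(-\ii)^3$ times the Fourier transform of the Euclidean cumulant. This gives \eqref{germ} at Euclidean points, which form a set of uniqueness.

Finally, $\partial_s$ is tangent to the mass shell and belongs to the open cone $\mc C''$. So the wave front set of \eqref{amp} contains no conormal to the shell near $k_0$, and restriction to the shell commutes with taking boundary values \cite[\S\S8.1--8.2]{Hormander}. Theorem \ref{T:LSZ} gives the last assertion.
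\end{proof}

\subsection{Analyticity in the couplings}\label{S:coupling}

We can now expand the amplitude at complex energies and isolate the acnode graph.

\begin{prop}\label{P:expansion}
Let $s_1\in D_0$. The function $T_\lambda(s)$ extends holomorphically in $(\lambda,s)$ to a neighbourhood of $(0,s_1)$, and
\begin{equation}\label{exp}
T_\lambda(s)=\lambda^4\big(h_\beta(s)+\varsigma\,g_\beta(s)\big)+O(\lambda^5),
\end{equation}
where $h_\beta$ and $g_\beta$ are holomorphic on $D_0$ and independent of $\varsigma$. The function $g_\beta(s)$ extends holomorphically in $(\beta,s)$ to a neighbourhood of $(0,s_1)$, and $g_0(s)=4j(\omega)$ for $s=M_1^2+M_2^2+2M_2\omega$.
\end{prop}

\begin{proof}
The right side of \eqref{germ} is jointly holomorphic in $(\lambda,k)$, and it extends to $\mc D$ for every small $\lambda>0$. By Proposition \ref{P:hartogs}, $\mc A_\lambda(k)$ is jointly holomorphic near each point of $\{0\}\times\mc D$. Since $\ms M_l(\lambda)$ is holomorphic, \eqref{tl} gives the first claim.

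Consider a graph contributing to $\mc K_\lambda$, with $n_r$ vertices of type $r$. The field on an edge $rr'$ of the acnode graph has no external leg, so $n_r+n_{r'}$ is even. All $n_r$ thus have the same parity. Moreover, the legs require $n_1+n_3\ge1$ and $n_2+n_4\ge1$. Hence the order is at least four. At order four, either all $n_r$ are even and the graph does not depend on $\varsigma$, or all $n_r$ equal $1$. Therefore $\mc A_\lambda=\lambda^4(\mc H_\beta+\varsigma\mc G_\beta)+O(\lambda^5)$ near $k=0$. Using both signs of $\varsigma$, we see that $\mc H_\beta$ and $\mc G_\beta$ extend to $\mc D$, where the expansion persists. This gives \eqref{exp}, with $h_\beta$ and $g_\beta$ their restrictions to $\zeta_l=M_l^2$, $\vartheta=\vartheta_0$.

Near $k=0$, $\mc G_\beta$ is an integral over one vertex of each type. Each edge of the acnode graph contributes $\beta^{-2}\sinh(\beta^2C_e)$. The edge $e_j$ contributes $\cosh(\beta^2C_{e_j})$ if the two $\chi_j$ legs are attached to different vertices, and $-\sinh(\beta^2C_{e_j})$ otherwise. The covariances decay exponentially and have logarithmic singularities. So $\mc G_\beta(k)$ is jointly holomorphic near $(\beta,k)=(0,0)$. At $\beta=0$ four placements of the legs remain, and they are related by symmetries of the graph. Thus $\mc G_0=4I$. Proposition \ref{P:hartogs}, now applied in the variable $\beta$, shows that $\mc G$ is jointly holomorphic near each point of $\{0\}\times\mc D$. It remains to identify $\mc G_0$ on the mass shell.

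Let $k=(q,p_0,-q,-p_0)\in\mc W$ with $\Im q\in V_+$; all $q$ close to $q_0+\ii\eta\mathbf e$ qualify if $\eta>0$ is small. Join $k$ by a segment to $\ii\eta y'$. Along the segment, $\Im k_1\in V_+$ and $k_2=-k_4\in[0,1]\,p_0$. Formula \eqref{I} is therefore holomorphic on a convex neighbourhood $\mc N$ of the segment. The segment lies in $\overline{\mc T}$, so the convex set $\mc N\cap\mc T$ contains points near $0$ and points arbitrarily near $k$. It follows that $\mc G_0=4I$ on $\mc N\cap\mc T$, and by continuity that $\mc G_0(k)=4J(q^2,q^0)$.

The generator of boosts annihilates $\mc G_0$ near $0$, hence on $\mc D$. So $\mc G_0$ does not depend on $\vartheta$ in $\mc W$. On the slice $\zeta_1=\zeta_3=\zeta$, $\zeta_2=\zeta_4=M_2^2$, it is thus a holomorphic function of $(\zeta,\omega)$ on a convex open set $\mc W'$, where $s=\zeta+M_2^2+2M_2\omega$. We have just seen that it equals $4J$ on an open subset of the convex set $\mc W'\cap\mc V$. It equals $4J$ on all of $\mc W'\cap\mc V$, which contains the points $(M_1^2,\omega)$ with $\omega\in\Hp$ near $\omega_0$.
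\end{proof}

\subsection{Failure of the dispersion relation}\label{S:end}

\begin{proof}[Proof of Theorem \ref{T:main} b)]
Let $E$ be the set of $\beta$ for which $g_\beta$ extends holomorphically from $D_0$ to $\mc U$. If $E$ were not sparse, Propositions \ref{P:expansion} and \ref{P:hartogs} would extend $g_0$ to $\mc U$. This is impossible, since by Theorem \ref{T:graph} the function $g_0$ is meromorphic on $\Hp$ with a pole at $s_*\in\mc U$. So $E$ is sparse.

Let $\beta\notin E$. At least one of the two functions $h_\beta\pm g_\beta$ does not extend to $\mc U$, and we choose $\varsigma$ accordingly. Let $E'$ be the set of small $\lambda>0$ for which $T$ continues to $\mc U$. For $\lambda\in E'$, the continuation has the same boundary value as $T_\lambda$ on an interval, so it equals $T_\lambda$ on $D_0$. If $E'$ were not sparse, Proposition \ref{P:hartogs} would extend every Taylor coefficient of $T_\lambda$ to $\mc U$. By \eqref{exp}, this contradicts the choice of $\varsigma$.
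\end{proof}

\section*{Conclusion}

The Wightman axioms, a mass gap and the stability of the scattered particles do not imply a forward dispersion relation. By Corollary \ref{C:far}, they do not even confine the singularities to a disc whose radius depends only on the two masses and on the gap. A proof of upper half-plane analyticity which covers two dimensions must therefore use further information, such as the position of the thresholds.

Our non-perturbative statement is restricted to 1+1 dimensions. In three and four dimensions we have only treated the Feynman integral. Also, \eqref{masses} implies $2m+\mu<M_1+M_2$, so that both the direct and the crossed channel of the graph open below the physical threshold. The example thus leaves undecided the processes for which only one channel does so, such as nucleon--nucleon scattering with the observed spectrum.

\appendix

\section{Propagation of analyticity in a parameter}\label{S:app}

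The following statement belongs to the family of separate analyticity theorems of Hartogs, Bernstein and Siciak \cite{Siciak}. We prove it in the form used above.

\begin{prop}\label{P:hartogs}
Let $\mc D\subset\Cx^n$ be open and connected, let $z_0\in\mc D$, and let $f(\lambda,z)$ be holomorphic on a polydisc centred at $(0,z_0)$. Let $E\subset(0,1)$ be a set which is not sparse. Assume that, for every small $\lambda\in E$, the germ of $f(\lambda,\cdot)$ at $z_0$ extends to a holomorphic function $f_\lambda$ on $\mc D$. Then, near each point of $\{0\}\times\mc D$, there is a holomorphic function of $(\lambda,z)$ which equals $f_\lambda(z)$ for $\lambda\in E$. In particular, all the derivatives $\partial_\lambda^Nf(0,\cdot)$ extend holomorphically to $\mc D$.
\end{prop}

\begin{proof}
Let $\mc D'$ be the set of $z\in\mc D$ such that the conclusion holds near $(0,z)$. It is open and contains $z_0$. By connectedness, it suffices to show that a polydisc in $\mc D$ whose centre is in $\mc D'$ lies in $\mc D'$. We may take it to be the unit polydisc.

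Expand the local extension as $\sum_\alpha a_\alpha(\lambda)z^\alpha$. By Cauchy's inequalities, the subharmonic functions $u_\alpha=|\alpha|^{-1}\log|a_\alpha|$, $\alpha\ne0$, are uniformly bounded above on a disc around $0$. The function $u=\limsup_{|\alpha|\to\infty}u_\alpha$ is at most $0$ on the part of $E$ near the origin. By the Brelot--Cartan theorem \cite[\S3.4]{Ransford}, its upper semicontinuous regularisation $u^*$ is subharmonic or identically $-\infty$, and $u^*=u$ outside a polar set.

Suppose that $u^*(0)>0$. The open set $\{u^*<u^*(0)/2\}$ is then thin at $0$. By Wiener's criterion, it meets $(0,1)$ in a set of finite logarithmic measure \cite[\S5.4]{Ransford}. A polar set has zero length. These two sets cover $E$ near $0$, so $E$ would be sparse. Hence $u^*(0)\le0$.

Given $\epsilon>0$, we now have $u<\epsilon$ on a disc around $0$. By Hartogs' lemma, $u_\alpha\le2\epsilon$ on a smaller disc for all large $|\alpha|$. For $\lambda$ in this disc, the series converges locally uniformly on $\max_i|z_i|<\ee^{-2\epsilon}$. As $\epsilon$ is arbitrary, the unit polydisc lies in $\mc D'$.

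The local extensions are unique, because $E$ accumulates at $0$. Their Taylor coefficients at $\lambda=0$ therefore patch together on $\mc D$.
\end{proof}

\end{document}
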